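\documentclass[oneside,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem{question}[definition]{Question}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\AAA}{\mathsf{A}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\corr}{\mathrm{corr}}
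\newcommand{\Div}{\mathrm{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\stable}{\mathcal{F}_{\mathrm{stb}}}

\begin{document}
\title{Weak spectral dependence, classicality, and black noises in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Vidmar, a noise Boolean algebra is classical iff its spectral measure is equivalent to a probability that makes the two sides of every cut independent. There is a companion criterion for blackness.

In both criteria independence is replaced by a bound on correlations, and any constant less than one will do. For continuous noise complete algebras, among them the completions of noises over $\RR^d$, no uniformity is needed. It suffices that each cut have maximal correlation less than one, or else that the density relative to the product of the marginals have a finite superlinear moment. Neither threshold can be relaxed.

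On the nonclassical side, every factorizing measure class of random compact sets that is closed under independent unions is shown to be the spectral type of a noise. This gives isometry-invariant black noises over $\RR^d$ for every $d$, with spectral sets of any prescribed Hausdorff dimension from $[0,1]$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A noise Boolean algebra $B$, in the sense of Tsirelson \cite{tsirelson}, records the ways in which a probability space is cut into two independent parts $x$ and $x'$. The associated conditional expectations commute, and their joint spectrum behaves like a random set. This set is finite when $B$ is classical, and is empty or infinite when $B$ is black. Vidmar \cite[Theorem~9.17]{vidmar} characterized both cases through probabilities on the spectrum under which the parts of the random set in $x$ and in $x'$ are exactly independent, for all $x\in B$. He later carried the criterion over to unital factorizations of Hilbert spaces \cite[Theorem~5.2]{vidmar-fock}, still assuming exact independence.

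Our first contribution is to find out how little of this independence is needed. For arbitrary $B$ it is enough that the events of hitting two disjoint regions have correlation bounded away from $1$ (Theorem~\ref{thm:uniform}). For continuous noise complete $B$ more is true: every spectral probability that charges infinite sets has a single cut across which the maximal correlation is $1$ and the mutual information is infinite. Any superlinear divergence may replace the mutual information (Theorem~\ref{thm:pointwise}). The atom at the empty set required in \cite{vidmar} is then not needed either.

The second contribution concerns what lies beyond these criteria. Apart from fixed atoms, a classical spectrum is a Poisson process of points \cite[Sections~8.2 and~9.1]{vidmar}. We show that the union of a finite Poisson process of \emph{compact sets} is also the spectrum of a noise, provided only that its measure class satisfies the necessary factorization property. A group of symmetries can be carried along (Theorem~\ref{thm:realization}). Factorization alone does not suffice (Example~\ref{ex:not-spectral}), which answers the last part of \cite[Question~9.12]{vidmar} in the negative. As an application we obtain black noises in all dimensions (Theorem~\ref{thm:black}), a problem recorded as open in \cite[Section~2.3]{vidmar}. In the plane the known black noises are those of percolation \cite{schramm}, of the Brownian web \cite{ellis} and, recently, of the directed landscape \cite{ggh}. We know of no earlier example over $\RR^d$ with $d\geq 3$.

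Several ideas are borrowed. Random elements of finite subalgebras were used by Tsirelson \cite[Section~7]{tsirelson}. Black noises were first obtained, by Tsirelson and Vershik \cite{tv}, as projective limits under nonlinear maps; ours are such limits too, under different maps. Factorizing measure classes of random sets come from Tsirelson \cite{tsirelson-sets} and Liebscher \cite{liebscher}. Liebscher realized all stationary ones on an interval as invariants of product systems of \emph{Hilbert} spaces. That is the closest precursor of Theorem~\ref{thm:realization}, but it does not provide independent $\sigma$-fields.

\section{Setting, notation, preliminaries}

We collect the known facts that will be used. For Items~\ref{p:algebra}--\ref{p:cut} see \cite{tsirelson} and \cite[Sections~2 and~7.1]{vidmar}.

\begin{enumerate}[wide,labelindent=0pt,label=\textbf{(\alph*)}]
\item We write $\nu[f]$ for an integral, $f\cdot\nu$ for the measure with density $f$, and $[k]:=\{1,\ldots,k\}$. For functions $\Vert\cdot\Vert$ is the $\LL^2$-norm; for signed measures it is the total variation norm. The probability $\PP$ has a separable (real) $\LL^2(\PP)$. Its complete sub-$\sigma$-fields form the lattice $\hat\PP$, with extremes $0_\PP$ and $1_\PP$, and $\PP_x:=\PP[\,\cdot\,\vert x]$.

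\item\label{p:algebra} $B$ is a \emph{noise Boolean algebra}: a distributive sublattice of $\hat\PP$, containing $0_\PP$ and $1_\PP$, in which each $x$ has a complement $x'$ independent of $x$. We put $B_x:=\{u\in B:u\subset x\}$. Elements with $u\land v=0_\PP$ are \emph{disjoint}; they are independent. A \emph{partition} is a finite disjoint family with join $1_\PP$.

The closure $\Cl(B)$ is taken for strong convergence of conditional expectations. Its members that have an independent complement in $\Cl(B)$ form a noise Boolean algebra $\overline B$, and $B$ is \emph{noise complete} if $B=\overline B$.

The \emph{first chaos} consists of the $f\in\LL^2(\PP)$ with $f=\PP_xf+\PP_{x'}f$ for all $x\in B$. It is the same for $B$ and $\overline B$, and it generates the stable $\sigma$-field $\stable$. The algebra is \emph{classical} if $\stable=1_\PP$ and \emph{black} if $\stable=0_\PP\neq1_\PP$.

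\item The von Neumann algebra generated by the $\PP_x$, $x\in B$, is identified with $\LL^\infty(\mu)$ for a standard probability space $(S,\Sigma,\mu)$, the \emph{spectral space}. Relations on $S$ are meant a.e.-$\mu$. The operator $\PP_x$ corresponds to a set $S_x$. These sets generate $\Sigma$, $S_{x\land y}=S_x\cap S_y$, and $S_{0_\PP}=\{\emptyset_S\}$ is an atom. Also $x_n\uparrow1_\PP$ iff $S_{x_n}\uparrow S$. For $f\in\LL^2(\PP)$ put $\mu_f(E):=\Vert Q_Ef\Vert^2$, where $Q_E$ is the projection corresponding to $E\in\Sigma$. The $\mu_f$ are exactly the finite measures $\ll\mu$. A \emph{spectral probability} is any probability $\nu\ll\mu$.

\item\label{p:count} Let $E_x:=S\setminus S_{x'}$, the event that $x$ is hit. Then $E_{u\lor v}=E_u\cup E_v$. Hence $\sum_{p\in P}\one_{E_{p\land x}}$ increases as the partition $P$ is refined, and its essential supremum $K_x$ is the increasing limit along some sequence of partitions. For disjoint $u,v$ we have $K_{u\lor v}=K_u+K_v$. So the events $E^\infty_x:=\{K_x=\infty\}\subset E_x$ satisfy $E^\infty_{u\lor v}=E^\infty_u\cup E^\infty_v$.

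With $K:=K_{1_\PP}$, the projection $\PP_{\stable}$ corresponds to $\{K<\infty\}$. Thus $B$ is classical iff $\{K<\infty\}=S$, and black iff $\{K<\infty\}=\{\emptyset_S\}\neq S$.

\item\label{p:cut} Put $\Sigma_x:=\sigma(E_u:u\in B_x)$. Then $\Sigma_x\lor\Sigma_{x'}=\Sigma$, and for each $x$ some probability $\gamma\sim\mu$ makes $\Sigma_x$ and $\Sigma_{x'}$ independent \cite[(7.17), (7.18)]{tsirelson}. For a spectral probability $\nu=h\cdot\gamma$ let
\[\nu^x:=\big(\gamma[h\vert\Sigma_x]\,\gamma[h\vert\Sigma_{x'}]\big)\cdot\gamma .\]
This is the unique spectral probability that agrees with $\nu$ on $\Sigma_x$ and on $\Sigma_{x'}$ and makes them independent. Since $h$ vanishes wherever one of its conditional expectations does, always $\nu\ll\nu^x$.

\item\label{p:vidmar} From \cite[Corollary~9.16]{vidmar} we take the following existence statement: \emph{there is a probability $\nu\sim\mu(\cdot\cap\{K<\infty\})$ with $\nu=\nu^x$ for all $x\in B$.}

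\item\label{p:chaos} A \emph{white noise} $W$ on a standard $\sigma$-finite space $(X,\lambda)$ is a linear isometry of $\LL^2(\lambda)$ onto a space of centered Gaussian variables. Atoms of $\lambda$ are allowed. A square-integrable functional of $W$ has a chaos expansion $f=\sum_q\mathsf I_q(f_q)$ with symmetric kernels $f_q$ \cite[Chapters~4 and~7]{janson}. We view
\[\sigma_f:=\sum_{q\geq0}q!\,f_q^2\cdot\lambda^{q}\]
as a measure on \emph{configurations} $s$, that is, unordered finite tuples of points of $X$. It has mass $\Vert f\Vert^2$, and $\Vert\sigma_f-\sigma_{\tilde f}\Vert\leq\Vert f-\tilde f\Vert\Vert f+\tilde f\Vert$. For fixed $E$, $\sigma_f(E)$ is the squared norm of an orthogonal projection of $f$. For $E=\{s\subset O\}$ this projection is conditioning on the restriction of $W$ to $O$.

If $W=W'\circ J$ for a white noise $W'$ and an isometry $J$, then the kernels of $f$ relative to $W'$ are $J^{\otimes q}f_q$. For two independent white noises one may expand first in one and then in the other, a configuration being a pair of configurations.
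\end{enumerate}

\section{Weak spectral dependence, classicality and blackness}

The event that the spectral set is infinite can be read off, almost exactly, on each side of a suitable cut (Lemma~\ref{lem:sprinkle}). One application of this gives the criterion for general $B$ (Theorem~\ref{thm:uniform}). Infinitely many applications, on disjoint regions, can be glued into a single cut (Theorem~\ref{thm:pointwise}).

\begin{definition}
Let $\nu$ be a spectral probability. The maximal correlation $\rho_\nu(x)$ is the supremum of the $\nu$-correlations between a $\Sigma_x$-measurable and a $\Sigma_{x'}$-measurable square-integrable variable. Correlation with a constant counts as $0$. Put
\[\kappa(\nu):=\sup\{\corr_\nu(\one_{E_u},\one_{E_v}):u,v\in B\text{ disjoint}\}\ \leq\ \sup_{x\in B}\rho_\nu(x)\leq 1.\]
A Borel map $\Phi:[0,\infty)\to[0,\infty)$ is \emph{superlinear} if $\Phi(t)/t\to\infty$ as $t\to\infty$. For such $\Phi$ put
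\[\Div^\Phi_\nu(x):=\nu^x\big[\Phi(\dd\nu/\dd\nu^x)\big].\]
The choice $\Phi(t)=t\log t-t+1$ gives the mutual information of $\Sigma_x$ and $\Sigma_{x'}$.
\end{definition}

\subsection{Uniform bounds on correlations}

\begin{lemma}\label{lem:sprinkle}
Let $\nu$ be a spectral probability, $x\in B$ and $\epsilon>0$. There are disjoint $u,v\in B_x$ with $\nu(E_u\triangle E^\infty_x)+\nu(E_v\triangle E^\infty_x)<\epsilon$.
\end{lemma}
\begin{proof}
Take partitions $P_n$ with $k_n:=\sum_{p\in P_n}\one_{E_{p\land x}}\uparrow K_x$, and let $t\in(0,1/2)$. Independently for each $p\in P_n$, include $p\land x$ in $u$ with probability $t$, in $v$ with probability $t$, and in neither otherwise. A point $s\in S$ lies outside $E_u$ with probability $(1-t)^{k_n(s)}$. So the expected value of $\nu(E_u\triangle E^\infty_x)$, and also of $\nu(E_v\triangle E^\infty_x)$, is
\[\nu[(1-t)^{k_n};K_x=\infty]+\nu[1-(1-t)^{k_n};K_x<\infty].\]
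By bounded convergence this tends to $0$ as first $n\to\infty$ and then $t\downarrow0$. Some realization of $(u,v)$ is therefore as required.
\end{proof}

\begin{theorem}\label{thm:uniform}
If a spectral probability $\nu$ has $\kappa(\nu)<1$, then $\nu(K<\infty)\in\{0,1\}$. Moreover:
\begin{enumerate}[(i)]
\item $B$ is classical iff $\kappa(\nu)<1$ for some probability $\nu\sim\mu$.
\item Assume $0_\PP\neq1_\PP$. Then $B$ is black iff $\kappa(\nu)=1$ for every spectral probability with $0<\nu(\{\emptyset_S\})<1$.
\end{enumerate}
\end{theorem}

\begin{remark}
Spectral independence forces $\kappa(\nu)=0$, so together with \ref{p:vidmar} this contains \cite[Theorem~9.17]{vidmar}. The new hypothesis survives bounded changes of density. Indeed, if $c\gamma\leq\nu\leq C\gamma$ with $c>0$ and $\gamma=\gamma^x$ for all $x$, then $\nu\geq cC^{-2}\nu^x$, whence $\kappa(\nu)\leq1-cC^{-2}$.
\end{remark}

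\begin{proof}
By Lemma~\ref{lem:sprinkle} there are disjoint $u_n,v_n$ such that $\one_{E_{u_n}}$ and $\one_{E_{v_n}}$ both tend to $\one_{\{K=\infty\}}$ in $\LL^2(\nu)$. If the limit is not $\nu$-a.s.\ constant, their correlation tends to $1$. This proves the first claim.

If $\nu\sim\mu$ and $\kappa(\nu)<1$, then $\nu(K<\infty)\geq\nu(\{\emptyset_S\})>0$. So $\nu(K<\infty)=1$ and $B$ is classical. If $B$ is black, then $\nu(K<\infty)=\nu(\{\emptyset_S\})$, and the first claim gives the condition in (ii). The two remaining implications follow from \ref{p:vidmar}.
\end{proof}

\begin{remark}
The first claim uses only the relation $S_{x\land y}=S_x\cap S_y$ and the definition of $K$. It therefore applies to unital factorizations as well, and weakens condition (F) of \cite[Theorem~5.2]{vidmar-fock} in the same way. Also, with $\nu=\mu$ the proof gives $S_{u_n'}\to\{K<\infty\}$ in measure. Hence always $\stable\in\Cl(B)$, as was asked in \cite[Section~7.2]{vidmar}.
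\end{remark}

\subsection{One cut at a time}

\begin{definition}
$B$ is \emph{continuous} if for all $f\in\LL^2(\PP)$ and $\epsilon>0$ there is a partition $P$ with $\mu_f(E_p)=\Vert f-\PP_{p'}f\Vert^2<\epsilon$ for all $p\in P$.
\end{definition}

\begin{remark}
Continuity follows from the minimal up continuity of \cite{tv}, namely that $\lor M=1_\PP$ for every maximal ideal $M$. Otherwise, for some $f$ and $\epsilon$, the $p$ with $\mu_f(E_p)<\epsilon$ would all lie in one maximal ideal $M$. Martingale convergence would give $x\in M$ with $\Vert f-\PP_xf\Vert^2<\epsilon$, and then also $x'\in M$, which is absurd.

Every noise over $\RR$ is minimally up continuous \cite[Section~1.6]{tsirelson}, and continuity passes to larger algebras. So the next theorem applies to the noise completion of every noise over $\RR^d$. Recall that completion affects neither classicality nor blackness.
\end{remark}

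\begin{theorem}\label{thm:pointwise}
Let $B$ be continuous and noise complete, and let $\Phi$ be superlinear. For every spectral probability $\nu$ with $\nu(K=\infty)>0$ there is an $x\in B$ such that
\[\rho_\nu(x)=1\quad\text{and}\quad\Div^\Phi_\nu(x)=\infty.\]
Call $\nu$ \emph{weakly dependent} if for each $x\in B$ at least one of $\rho_\nu(x)<1$ and $\Div^\Phi_\nu(x)<\infty$ holds. Then:
\begin{enumerate}[(i)]
\item $B$ is classical iff some probability $\nu\sim\mu$ is weakly dependent.
\item Assume $0_\PP\neq1_\PP$. Then $B$ is black iff $\delta_{\emptyset_S}$ is the only weakly dependent spectral probability.
\end{enumerate}
\end{theorem}

\begin{remark}[Sharpness]
Always $\rho_\nu(x)\leq1$ and $\nu^x[\dd\nu/\dd\nu^x]=1$, so the two thresholds are the natural limits.

Continuity cannot be dropped. The simplest nonclassical algebra \cite[Section~1.2, Example~1.9]{tsirelson} is noise complete, and for each of its members $x$ one of $\Sigma_x$, $\Sigma_{x'}$ is finite. For $\nu\sim\mu$ the density $\dd\nu/\dd\nu^x$ is then bounded. Also the supremum $\rho_\nu(x)$ is attained, so it is less than $1$, because $\Sigma_x\cap\Sigma_{x'}$ is trivial by \ref{p:cut}. In particular uniformity is needed in Theorem~\ref{thm:uniform}.

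Noise completeness cannot be dropped. Restrict a black noise over $\RR$ to the countable algebra generated by the rational intervals. For any $\nu$ the de la Vall\'ee-Poussin lemma gives a single superlinear $\Phi$ that makes all of the countably many $\Div^\Phi_\nu(x)$ finite.
\end{remark}

\begin{proof}
Assertions (i) and (ii) follow from the first claim, \ref{p:count} and \ref{p:vidmar}. We prove the first claim.

\textbf{Disjoint regions that carry infinitely many points.} We construct $1_\PP=z_1\supset z_2\supset\cdots$ in $B$ with $\nu(E^\infty_{z_k})>0$. Given $z_k$, apply continuity to the measure $\mu+\nu$. This gives a partition all of whose members $p$ satisfy $\mu(E_p)<1/k$ and $\nu(E_p)<\nu(E^\infty_{z_k})$. By \ref{p:count}, for one of them $z_{k+1}:=z_k\land p$ has
\[0<\nu(E^\infty_{z_{k+1}})<\nu(E^\infty_{z_k}).\]
The elements $w_k:=z_k\land z_{k+1}'$ are then disjoint, and $d_k:=\nu(E^\infty_{w_k})>0$. Since $\mu(E_{z_k})\to0$, we have $d_k\to0$ and $w_1\lor\cdots\lor w_k=z_{k+1}'\uparrow1_\PP$.

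\textbf{Cutting one region.} Fix $k$ and choose $\eta\in(0,2^{-k}]$ so small that
\begin{equation}\label{eq:eta}
\frac{d_k}{4}\inf_{t>1/(8\eta)}\frac{\Phi(t)}{t}\geq k.
\end{equation}
Split $w_k$ into disjoint $p_1,\ldots,p_n\in B$ with $\nu(E_{p_i})\leq\eta$. By Lemma~\ref{lem:sprinkle} there are disjoint $u_i,v_i\in B_{p_i}$ and a set $R$ with $\nu(R)\leq\eta d_k$, such that off $R$ the sets $E_{u_i}$, $E_{v_i}$, $E^\infty_{p_i}$ coincide for every $i$. Put $u^k:=\lor_iu_i$ and $v^k:=\lor_iv_i$. These are disjoint members of $B_{w_k}$, and
\[\nu(E_{u^k}\cap E_{v^k})\geq(1-\eta)d_k,\qquad\max\{\nu(E_{u^k}),\nu(E_{v^k})\}\leq(1+\eta)d_k.\]
As $d_k\to0$ and $\eta\leq2^{-k}$, it follows that
\begin{equation}\label{eq:corr}
\corr_\nu(\one_{E_{u^k}},\one_{E_{v^k}})\to1\quad\text{as }k\to\infty.
\end{equation}

Now let $x\in B$ be any element with $u^k\subset x$ and $v^k\subset x'$. Put $F_i:=E_{u_i}\setminus\cup_{j<i}E_{u_j}\in\Sigma_x$, and define $\tilde F_i\in\Sigma_{x'}$ from the $v_i$ in the same way. The set $C:=\cup_i(F_i\cap\tilde F_i)$ contains $E^\infty_{w_k}\setminus R$. Hence $\nu(C)\geq d_k/2$, whereas
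\[\nu^x(C)=\sum_i\nu(F_i)\nu(\tilde F_i)\leq\eta\,\nu(E_{u^k})\leq2\eta d_k.\]
With $h:=\dd\nu/\dd\nu^x$ we get $\nu(C\cap\{h\leq1/(8\eta)\})\leq d_k/4$, so $\nu(h>1/(8\eta))\geq d_k/4$. By \eqref{eq:eta},
\begin{equation}\label{eq:div}
\Div^\Phi_\nu(x)\geq\nu[\Phi(h)/h;\,h>1/(8\eta)]\geq k.
\end{equation}

\textbf{Gluing.} Let $x:=\lor_ku^k$ and $y:=\lor_k(w_k\land(u^k)')$. These are increasing limits of members of $B$, so they lie in $\Cl(B)$. They are independent, because their finite partial joins are. Also $x\lor y=\lor_kw_k=1_\PP$. Thus $x,y\in\overline B=B$ and $y=x'$. We have $u^k\subset x$ and $v^k\subset x'$ for every $k$, so \eqref{eq:corr} and \eqref{eq:div} finish the proof.
\end{proof}

Square-integrable multiplicative integrals are stable \cite[Proposition~9.13]{vidmar}. In the present setting a single product may be replaced by a finite sum of products.

\begin{corollary}
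Let $B$ be continuous and noise complete, and let $f\in\LL^2(\PP)$. Suppose that for each $x\in B$, $f$ is a finite sum of products $g\tilde g$ with $g\in\LL^2(\PP\vert_x)$ and $\tilde g\in\LL^2(\PP\vert_{x'})$. The number of terms may depend on $x$. Then $f$ is $\stable$-measurable.
\end{corollary}
\begin{proof}
Assume $\Vert f\Vert=1$, put $\nu:=\mu_f$ and fix $x$. Write $f=\sum_{i\in[r]}c_ig_i\tilde g_i$ with $c_i>0$ and with $(g_i)$, $(\tilde g_i)$ orthonormal. Then $\nu^x=\sum_{i,j}c_i^2c_j^2\mu_{g_i\tilde g_j}$. Indeed, for $u\in B_x$ and $v\in B_{x'}$ both sides give $S_{u\lor v}=S_{u\lor x'}\cap S_{x\lor v}$ the mass $(\sum_ic_i^2\Vert\PP_ug_i\Vert^2)(\sum_jc_j^2\Vert\PP_v\tilde g_j\Vert^2)$. By Cauchy--Schwarz, $\nu\leq r\sum_ic_i^2\mu_{g_i\tilde g_i}$. So $\dd\nu/\dd\nu^x$ is bounded. Theorem~\ref{thm:pointwise} with $\Phi(t)=t^2$ gives $\mu_f(K=\infty)=0$.
\end{proof}

\section{Noises with a prescribed spectrum}

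We now start from a random compact set and build a noise that has it as its spectrum (Theorem~\ref{thm:realization}). The building blocks are white noises, each standing in for a random set. Mixtures of sets are imitated by sums of white noises, and independent unions by normalized scalar products in high dimension (Lemma~\ref{lem:product}).

\subsection{Factorizing measure classes}

The following are given throughout this section.
\begin{itemize}
\item A metric space $T$ whose closed balls are compact.
\item A locally compact second countable group $G$, possibly trivial, that acts continuously on $T$ by isometries. Its left Haar measure is $\lambda$.
\item A $G$-invariant algebra $\AAA$ of Borel subsets of $T$ that contains arbitrarily small neighborhoods of every point.
\end{itemize}
We fix a countable subalgebra $\AAA_0\subset\AAA$ that still contains such neighborhoods. Let $\CC$ be the Polish space of compact subsets of $T$ under the Hausdorff metric, with $\emptyset$ as an isolated point. Its generic element is $Z$. For measures on $\CC$, $gm$ is the image of $m$ under $Z\mapsto gZ$, and $m_1*m_2$ is the image of $m_1\times m_2$ under union. The empty convolution is $\delta_\emptyset$.

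A probability $m$ on $\CC$ \emph{avoids boundaries} if $m(Z\cap\partial A\neq\emptyset)=0$ for all $A\in\AAA$. Then $Z\cap A$ is a.s.\ a compact subset of the interior $A^\circ$, and we denote its law by $m_A$.

\begin{definition}\label{def:type}
Let $m$ avoid boundaries. It is \emph{factorizing} if
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $m(\{\emptyset\})>0$ and $gm\sim m$ for all $g\in G$;
\item\label{F2} $m\sim m_A*m_{T\setminus A}$ for all $A\in\AAA$.
\end{enumerate}
It is \emph{union-closed} if $m*m\ll m$.

A \emph{noise over $(\AAA,G)$} is a homomorphism of bounded lattices $N:\AAA\to\hat\PP$, with $N_A$ independent of $N_{T\setminus A}$, together with a strongly continuous action $\Theta$ of $G$ by automorphisms of $\PP$ such that $\Theta_gN_A=N_{gA}$. It has \emph{spectral type} $m$ if there are measures $m_f$ on $\CC$, $f\in\LL^2(\PP)$, whose common null sets are exactly the null sets of $m$, and which satisfy
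\begin{equation}\label{eq:type}
m_f(Z\subset A)=\Vert\PP_{N_A}f\Vert^2,\qquad A\in\AAA.
\end{equation}
\end{definition}

\begin{remark}\label{rmk:necessary}
The open sets $\{Z\subset A^\circ\}$, $A\in\AAA_0$, separate the points of $\CC$. So modulo $m$ the sets $\{Z\subset A\}$ form a generating $\pi$-system, and \eqref{eq:type} determines $m_f$. By Dynkin's lemma every Borel set $E$ has $m_f(E)=\Vert Q_Ef\Vert^2$ for a projection $Q_E$ from the von Neumann algebra generated by the $\PP_{N_A}$. Thus $(\CC,m)$ is a spectral space for the range of $N$, with $S_{N_A}=\{Z\subset A\}$ and $\mu_f=m_f$.

A spectral type is necessarily factorizing. Indeed $m_1=\delta_\emptyset$ and $m_{\Theta_gf}=gm_f$ give \ref{F1}, and Item~\ref{p:cut} gives \ref{F2}.
\end{remark}

\begin{theorem}\label{thm:realization}
Every union-closed factorizing probability $m$ is the spectral type of a noise over $(\AAA,G)$. If $m\neq\delta_\emptyset$ and $m(\vert Z\vert=1)=0$, then this noise is black.
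\end{theorem}

A factorizing $m$ is union-closed iff it is equivalent to $e^{-1}\sum_km^{*k}/k!$, the law of the union of a Poisson process of compact sets. Before the proof we note a case in which the condition is automatic, and show that it cannot be omitted in general.

\begin{corollary}
Suppose $m$ avoids boundaries and two independent samples from $m$ are a.s.\ disjoint. Then $m$ is the spectral type of a noise over $(\AAA,G)$ iff it is factorizing.
\end{corollary}
\begin{proof}
Necessity is Remark~\ref{rmk:necessary}. Conversely, disjoint compact sets are separated by a member of $\AAA_0$. So $m*m\leq\sum_{A\in\AAA_0}m_A*m_{T\setminus A}\ll m$, and Theorem~\ref{thm:realization} applies.
\end{proof}

\begin{example}\label{ex:not-spectral}
Let $T=\NN\cup\{\infty\}$, let $G$ be trivial and let $\AAA$ be the clopen sets. Let $Z_0$ and $Z_1$ be the closures of the even and of the odd numbers. Let $m$ charge exactly the sets that differ from $\emptyset$, $Z_0$ or $Z_1$ by a finite subset of $\NN$. Then $m$ is factorizing.

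Suppose it were the spectral type of $N$. Take unit vectors $f_j$ with $m_{f_j}=\delta_{Z_j}$, $j\in\{0,1\}$. Then $f_j$ is measurable for $x_j:=\land_nN_{Z_j\cup[n,\infty]}$. Since $m(Z=\{\infty\})=0$, we have $\PP_{x_0}\PP_{x_1}=\lim_n\PP_{N_{[n,\infty]}}=\PP_{0_\PP}$. So $f_0$ and $f_1$ are independent, and $f:=f_0f_1$ has norm $1$. For each $n\in\NN$, one factor of $f$ is measurable for $N_{T\setminus\{n\}}$ and the other has conditional mean zero given this $\sigma$-field. Hence $m_f(n\notin Z)=0$ for all $n$. So $m_f=\delta_T$, which contradicts $m_f\ll m$.

Under $m$ every pattern of hits and misses of the cells $\{1\},\ldots,\{n\},[n+1,\infty]$ has positive mass. The condition proposed in \cite[Question~9.12]{vidmar} is therefore not sufficient.
\end{example}

\begin{question}
Which factorizing classes that are not union-closed are spectral types? We leave this open.
\end{question}

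\subsection{Schemes of white noises and their refinement}

Fix a union-closed factorizing $m$. The measures $\ll m$ are closed under $*$ and under the action of $G$. They include each $m_A$, since $m(\{\emptyset\})m_A\leq m_A*m_{T\setminus A}$.

\begin{lemma}\label{lem:shift}
If $\beta\ll m$ is a probability, then $\Vert h\beta-\beta\Vert\to0$ as $h$ tends to the identity of $G$.
\end{lemma}
\begin{proof}
Let $\psi>0$ be a probability density on $G$. By \ref{F1}, the image $\bar m$ of $(\psi\cdot\lambda)\times m$ under $(g,Z)\mapsto gZ$ is equivalent to $m$. Put $F(g,Z):=\psi(g)\frac{\dd\beta}{\dd\bar m}(gZ)$. Under the same map, $h\beta$ is the image of the measure with density $F(h^{-1}g,Z)$ relative to $\lambda\times m$. Now use the continuity of left translations in $\LL^1(\lambda\times m)$.
\end{proof}

\begin{definition}
A \emph{scheme} $\WW$ is a finite family $(W_i,\nu_i,O_i)_{i\in I}$ in which:
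\begin{itemize}
\item the $W_i$ are independent white noises on $(G,\lambda)$;
\item the \emph{window} $O_i$ is a bounded open subset of $T$;
\item the \emph{type} $\nu_i\ll m$ is a probability with $\nu_i(\emptyset\neq Z\subset O_i)=1$.
\end{itemize}
For $A\in\AAA$, let $\GG^\WW(A)$ be generated by the restrictions of the $W_i$ to the open sets $\{g\in G:g\overline{O_i}\subset A^\circ\}$. Together the $W_i$ form a white noise on $G\times I$. For a square-integrable functional $f$ of it put
\begin{equation}\label{eq:M}
M^\WW_f:=\int\Big(\mathop{\ast}_{(g,i)\in s}g\nu_i\Big)\,\sigma_f(\dd s).
\end{equation}
A scheme $\WW'$ \emph{refines} $\WW$ if the white noises of $\WW$ are realized as functionals of those of $\WW'$, in a way that commutes with left translations by $G$, and $\GG^\WW(A)\subset\GG^{\WW'}(A)$ for all $A\in\AAA$.
\end{definition}

In words, $M^\WW_f$ is obtained by replacing each point $(g,i)$ of $s$ with an independent set of law $g\nu_i$ and taking the union. Refinement is transitive. By \ref{p:chaos} and our assumptions on $m$,
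\begin{equation}\label{eq:M-basic}
M^\WW_f\ll m,\qquad\Vert M^\WW_f-M^\WW_{\tilde f}\Vert\leq\Vert f-\tilde f\Vert\Vert f+\tilde f\Vert.
\end{equation}

\begin{lemma}\label{lem:product}
Let $\WW$ be a scheme, $F$ a finite set of its square-integrable functionals, and $\epsilon>0$. Suppose that $\nu_i=\alpha*\beta$ for some $i$, where $\alpha,\beta\ll m$ are probabilities carried by non-empty sets. Suppose also that $\beta$ is carried by the subsets of an open set $O$ with $\overline O\subset O_i$.

Then there is a refinement $\WW'$ with $\Vert M^{\WW'}_f-M^\WW_f\Vert\leq\epsilon$ for all $f\in F$, obtained by replacing the $i$-th entry with finitely many entries whose type and window are $(\alpha,O_i)$ or $(\beta,O)$.
\end{lemma}
\begin{proof}
\textbf{Construction.} Let $V$ be a compact neighborhood of the identity with $V\overline O\subset O_i$, and let $k\in\NN$. Take independent white noises $X_1,\ldots,X_k,Y_1,\ldots,Y_k$, independent of the $W_j$, $j\neq i$. Assign $(\alpha,O_i)$ to each $X_l$ and $(\beta,O)$ to each $Y_l$. Choose a jointly measurable version of the $\RR^k$-valued field
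\[\xi_l(g):=\frac{Y_l(\one_{gV})}{\sqrt{k\lambda(V)}},\qquad g\in G,\ l\in[k],\]
and put $U(g):=\xi(g)/\vert\xi(g)\vert$. Define
\begin{equation}\label{eq:product}
W_i(\phi):=\sum_{l\in[k]}X_l(\phi U_l),\qquad\phi\in\LL^2(\lambda),
\end{equation}
where the Wiener integrals are taken conditionally on $Y$.

Given $Y$, the map $\phi\mapsto(\phi U_l)_l$ is a.s.\ an isometry. So $W_i$ is exactly a white noise, and it is independent of the other $W_j$. The definition commutes with left translations. If $\phi$ vanishes off an open set $H$, then $W_i(\phi)$ depends only on $X$ restricted to $H$ and on $Y$ restricted to $HV$. Moreover $g\overline{O_i}\subset A^\circ$ implies $gh\overline O\subset A^\circ$ for all $h\in V$. We have thus defined a refinement $\WW'$.

\textbf{The new chaos expansion.} Let $f\in F$. Conditionally on $Y$, expand $f$ in $X$ and the $W_j$, $j\neq i$. Consider a tuple whose $X$-points are $(g_1,l_1),\ldots,(g_r,l_r)$. By \ref{p:chaos}, the new kernel at this tuple equals the old kernel, with every $l_a$ replaced by $i$, multiplied by
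\[U_{\mathbf l}:=U_{l_1}(g_1)\cdots U_{l_r}(g_r),\qquad\mathbf l=(l_1,\ldots,l_r).\]
Expanding $U_{\mathbf l}$ in $Y$ now gives the following description of the measure $\sigma'_f$ of $f$ relative to $\WW'$. Sample $s$ from $\sigma_f$, and let $g_1,\ldots,g_r$ be its points with label $i$. Turn them into $X$-points with labels $\mathbf l\in[k]^r$ and add a configuration $t$ of $Y$-points, where $(\mathbf l,t)$ has law
\[\pi_s(\{\mathbf l\}\times\dd t):=\sigma^Y_{U_{\mathbf l}}(\dd t).\]
Here $\sigma^Y$ refers to the white noise $Y$ on $G\times[k]$. The measure $\pi_s$ is a probability because $\sum_{\mathbf l}U_{\mathbf l}^2=1$.

Call $(\mathbf l,t)$ \emph{good} if $t$ consists of exactly $r$ points that can be listed as $(g_ah_a,l_a)$ with $h_a\in V$, $a\in[r]$. We claim that
\begin{equation}\label{eq:bad}
\pi_s(\text{not good})\leq\epsilon_k(r),
\end{equation}
where $\epsilon_k(r)$ depends only on $k$ and $r$, and tends to $0$ as $k\to\infty$.

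Put $\xi_{\mathbf l}:=\prod_a\xi_{l_a}(g_a)$. Let $R_{\mathbf l}:=\xi_{\mathbf l}$ if the $l_a$ are pairwise distinct, and $R_{\mathbf l}:=0$ otherwise. For distinct labels $\xi_{\mathbf l}$ is a product of Wiener integrals over the disjoint sets $g_aV\times\{l_a\}$. So $\sigma^Y_{R_{\mathbf l}}$ is carried by the $t$ for which $(\mathbf l,t)$ is good. The projection property in \ref{p:chaos} then gives
\[\pi_s(\text{not good})\leq\sum_{\mathbf l}\Vert U_{\mathbf l}-R_{\mathbf l}\Vert^2\leq2\sum_{\mathbf l}\Vert U_{\mathbf l}-\xi_{\mathbf l}\Vert^2+2\sum_{\mathbf l}\Vert\xi_{\mathbf l}-R_{\mathbf l}\Vert^2.\]
The first sum on the right equals $\Vert1-\prod_a\vert\xi(g_a)\vert\Vert^2$. Each $k\vert\xi(g_a)\vert^2$ is chi-squared with $k$ degrees of freedom, so $\vert\xi(g_a)\vert\to1$ in every $\LL^p$, $p<\infty$. By H\"older's inequality the first sum tends to $0$, uniformly in $V$ and in the $g_a$. The second sum has at most $\binom r2k^{r-1}$ non-zero terms, and by H\"older's inequality each is at most $(2r-1)!!\,k^{-r}$. This proves \eqref{eq:bad}.

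\textbf{Comparison.} For good $(\mathbf l,t)$, the convolution in \eqref{eq:M} changes only in that each factor $g_a\nu_i=g_a\alpha*g_a\beta$ becomes $g_a\alpha*g_ah_a\beta$. With $\omega(V):=\sup_{h\in V}\Vert h\beta-\beta\Vert$ and $r=r(s)$ we obtain
\[\Vert M^{\WW'}_f-M^\WW_f\Vert\leq\int\min\{2,\ r\,\omega(V)+2\epsilon_k(r)\}\,\sigma_f(\dd s).\]
By Lemma~\ref{lem:shift} and bounded convergence, this is at most $\epsilon$ for all $f\in F$ once $V$ is small and $k$ is large.
\end{proof}

\begin{proposition}\label{prop:refine}
Let $\WW$ be a scheme, $F$ a finite set of its square-integrable functionals, and $\epsilon>0$. There is a refinement $\WW'$ whose windows all have diameter at most $\epsilon$, and for which $\Vert M^{\WW'}_f-M^\WW_f\Vert\leq\epsilon$ for all $f\in F$.
\end{proposition}
\begin{proof}
\textbf{Approximating the types.} Fix $i$. Call a probability $\beta\ll m$ \emph{small} if it is carried by the non-empty subsets of an open set of diameter at most $\epsilon$ whose closure lies in $O_i$. We claim that $\nu_i$ is a limit in total variation of finite mixtures of non-empty finite convolutions of small probabilities.

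After conditioning on an event of probability close to $1$, we may assume that $\nu_i$ is carried by the subsets of a compact $L\subset O_i$. Cover $L$ by disjoint $A_1,\ldots,A_n\in\AAA$ of diameter at most $\epsilon$ and with closures in $O_i$. Intersecting \ref{F2} with $C\in\AAA$ gives $m_C\sim m_{C\cap A}*m_{C\setminus A}$. By induction, the law of $(Z\cap A_l)_{l\in[n]}$ under $m$, and hence under $\nu_i$, has a density relative to $m_{A_1}\times\cdots\times m_{A_n}$.

By martingale convergence, the density under $\nu_i$ is approximated in $\LL^1$ by its averages over products of cells of a finite Borel partition of $\CC$. We make $\{\emptyset\}$ one of the cells. Taking unions, we approximate $\nu_i$ by finite mixtures of the measures
\[m_{A_1}(\cdot\vert C_1)*\cdots*m_{A_n}(\cdot\vert C_n),\]
where $C_1,\ldots,C_n$ are cells. Each factor is $\delta_\emptyset$ or small. The term in which all factors are $\delta_\emptyset$ has weight $\nu_i(\{\emptyset\})=0$. The claim follows.

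Replacing each type by one within distance $\eta$ changes $M_f^\WW$ by at most $\int\min\{2,\eta\vert s\vert\}\sigma_f(\dd s)$. So, at the cost of an error $\epsilon/2$, we may assume that $\nu_i=\sum_jp_{ij}\nu_{ij}$ for every $i$, where each $\nu_{ij}$ is a non-empty convolution of small probabilities.

\textbf{Removing the mixtures.} Realize $W_i$ as $\sum_j\sqrt{p_{ij}}\,W_{ij}$, with independent white noises $W_{ij}$ of type $\nu_{ij}$ and window $O_i$. This is a refinement. By \ref{p:chaos}, the new $\sigma_f$ arises from the old one by independently relabelling each point of label $i$ as $ij$ with probability $p_{ij}$. So $M_f$ does not change.

\textbf{Removing the convolutions.} Apply Lemma~\ref{lem:product} to any entry whose type has $r\geq2$ small factors, taking one of them as $\beta$. The entry is replaced by finitely many entries with $r-1$ factors or with one factor. Repeat this, allowing an error $2^{-n-1}\epsilon$ at the $n$-th application. By induction on the largest number of factors, after finitely many applications every type is a single small probability. Finally shrink each window that is still too large to the open set that witnesses smallness. This only enlarges the $\sigma$-fields $\GG(A)$, and it leaves $M_f$ unchanged.
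\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
For $m=\delta_\emptyset$ take the trivial noise. Otherwise put $m^\circ:=m(\cdot\vert Z\neq\emptyset)$.

\textbf{A sequence of schemes.} We construct successive refinements $\WW_0,\WW_1,\ldots$, starting from the empty scheme. Once $\WW_j$ has been constructed, we fix a dense sequence of its square-integrable functionals.

Given $\WW_{n-1}$, first adjoin an independent white noise $W$. Its window is an open ball $O$ and its type is $\nu:=m(\cdot\vert\emptyset\neq Z\subset O)$, where $O$ is so large that $\Vert\nu-m^\circ\Vert\leq2^{-n}$. This does not affect $M_f$ for the functionals $f$ of $\WW_{n-1}$. Put $e_n:=W(\one_V)/\sqrt{\lambda(V)}$, where $V$ is a compact neighborhood of the identity. By Lemma~\ref{lem:shift} we can choose $V$ so that $M_{e_n}=\lambda(V)^{-1}\int_Vg\nu\,\lambda(\dd g)$ is within $2^{-n}$ of $\nu$.

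Then obtain $\WW_n$ from Proposition~\ref{prop:refine} with $\epsilon=2^{-n}$. For $F$ take $e_1,\ldots,e_n$ together with the first $n$ terms of each of the dense sequences fixed so far.

Each scheme is coded by countably many real random variables, and those of $\WW_{n-1}$ are measurable functions of those of $\WW_n$. By Kolmogorov's extension theorem all the schemes live under one probability $\PP$, whose $\sigma$-field they generate. In particular $\LL^2(\PP)$ is separable. Write $\GG_n(A):=\GG^{\WW_n}(A)$, which increases with $n$, and put
\[N_A:=\lor_n\GG_n(A),\qquad A\in\AAA.\]
Then $N_\emptyset=0_\PP$ and $N_T=1_\PP$. Pairwise disjoint sets have independent $\sigma$-fields, because this is so for each $\GG_n$.

Left translations act on the spaces $\LL^2(\PP\vert_{\GG_n(T)})$ consistently and strongly continuously, by automorphisms. They extend to a strongly continuous action $\Theta$ by automorphisms of $\PP$. From $\Theta_g\GG_n(A)=\GG_n(gA)$ we get $\Theta_gN_A=N_{gA}$.

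\textbf{The measures $m_f$.} For $f\in\LL^2(\PP)$ put $f_n:=\PP[f\vert\GG_n(T)]$ and $M^n_f:=M^{\WW_n}_{f_n}$. By construction $(M^n_f)_n$ is Cauchy in total variation for a dense set of $f$. By \eqref{eq:M-basic} it is so for all $f$, and the limit $m_f$ satisfies $m_f\ll m$. Furthermore $m_1=\delta_\emptyset$ and $\Vert m_{e_n}-m^\circ\Vert\leq4\cdot2^{-n}$. Hence a set that is null for every $m_f$ is null for $m$.

\textbf{Factorization.} Let $A,C\in\AAA$, and put $A^{[n]}:=\{t\in T:\mathrm{dist}(t,T\setminus A)>2^{-n}\}$. By \ref{p:chaos}, $\Vert\PP[f\vert\GG_n(A)\lor\GG_n(C)]\Vert^2$ is the $\sigma_{f_n}$-measure of the event
\[\text{for each }(g,i)\in s,\quad g\overline{O_i}\subset A^\circ\ \text{ or }\ g\overline{O_i}\subset C^\circ.\]
Consider $s$ jointly with the union $Z$ that it produces in \eqref{eq:M}. The displayed event implies $Z\subset A\cup C$. It is in turn implied by $Z\subset A^{[n]}\cup C^{[n]}$, because each $g\overline{O_i}$ meets $Z$ and has diameter at most $2^{-n}$. Therefore
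\[M^n_f(Z\subset A^{[n]}\cup C^{[n]})\leq\Vert\PP[f\vert\GG_n(A)\lor\GG_n(C)]\Vert^2\leq M^n_f(Z\subset A\cup C).\]
By compactness of $Z$, the events on the left increase to $\{Z\subset A^\circ\cup C^\circ\}$. This equals $\{Z\subset A\cup C\}$ a.s.-$m$, as $m$ avoids boundaries. Since $M^n_f\to m_f$ in total variation, we conclude that
\[\Vert\PP[f\vert N_A\lor N_C]\Vert^2=m_f(Z\subset A\cup C).\]
Taking $C=A$ gives \eqref{eq:type}. Applying \eqref{eq:type} to $A\cup C$ then gives $N_A\lor N_C=N_{A\cup C}$. As $N_{A\setminus C}$, $N_{A\cap C}$ and $N_{C\setminus A}$ are independent, it follows that also $N_A\land N_C=N_{A\cap C}$. So $N$ is a noise over $(\AAA,G)$ of spectral type $m$.

\textbf{Blackness.} Let $f$ belong to the first chaos. Then $m_f(\{\emptyset\})=\PP[f]^2=0$, and $m_f(Z\subset A)+m_f(Z\subset T\setminus A)=m_f(\CC)$ for all $A\in\AAA_0$. So $m_f$-a.e.\ $Z$ is non-empty and is split by no member of $\AAA_0$. Such a $Z$ is a singleton. If $m(\vert Z\vert=1)=0$, this forces $f=0$. The noise is not trivial, as $e_1$ is a standard Gaussian variable.
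\end{proof}

\section{Black noises in all dimensions}

It remains to supply Theorem~\ref{thm:realization} with a factorizing random set that has no isolated points. Random Cantor sets will do.

Let $T=\RR^d$ and let $G_d$ be its full isometry group. Let $\AAA_d$ consist of the Borel sets $A$ such that, for every bounded $F\subset\partial A$, the $r$-neighborhood of $F$ has volume $O(r)$ as $r\downarrow0$. This is a $G_d$-invariant algebra. It contains all boxes, half-spaces, balls and bounded Lipschitz domains.

\begin{theorem}\label{thm:black}
For every $d\in\NN$ and every $\theta\in[0,1]$ there is a black noise over $(\AAA_d,G_d)$ whose non-empty spectral sets are a.e.\ perfect and of Hausdorff dimension $\theta$.
\end{theorem}

\begin{remark}
The noise stays black when restricted to the algebra generated by the boxes, by the last step of the preceding proof. Different $\theta$ give different spectral types, so in each dimension there is a continuum of non-isomorphic black noises.

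The range of $\theta$ cannot be enlarged within Definition~\ref{def:type}. A random compact set that a.s.\ misses each given hyperplane a.s.\ has a null projection on almost every line. By the projection theorem \cite[Chapter~9]{mattila} its dimension is then at most $1$. For earlier work on the dimension of spectral sets over $\RR$ see \cite[Section~6d]{tsirelson-scaling} and \cite{warren-watanabe}.
\end{remark}

\begin{proof}
Put $r_n:=2^{-n/\theta}/(n+1)$ if $\theta>0$, and $r_n:=3^{-n^2}$ if $\theta=0$. Then
\begin{equation}\label{eq:radii}
r_{n+1}<r_n/2,\qquad2^nr_n\to0,\qquad\frac{n\log2}{\log(1/r_n)}\to\theta.
\end{equation}
A ball of generation $n$ is a closed ball of radius $r_n$. Give it two children, which are disjoint balls of generation $n+1$ contained in it. The pair of their centers is uniform on the set of admissible pairs, which has positive volume in $\RR^{2d}$ by \eqref{eq:radii}. Continue independently. The intersection, over all generations, of the union of the descendants is a Cantor set. Let $\Lambda_n$ be its law when the initial ball has generation $n$ and a standard Gaussian center. Put
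\[\Lambda:=\sum_{n\geq1}2^{-n}\Lambda_n,\qquad m:=e^{-1}\sum_{k\geq0}\frac{\Lambda^{*k}}{k!}.\]
Then $m$ is union-closed and charges $\emptyset$. Its non-empty samples are perfect. The branching rule commutes with isometries and the Gaussian density is positive, so $g\Lambda_n\sim\Lambda_n$. Hence \ref{F1} holds.

\textbf{Boundaries.} Let $A\in\AAA_d$ and let $F\subset\partial A$ be compact. Under $\Lambda_n$ there are at most $2^j$ balls of generation $j\geq n$. The center of each is a standard Gaussian vector plus an independent displacement, so its density is at most $1$. Thus $\Lambda_n(Z\cap F\neq\emptyset)=O(2^jr_j)$, which tends to $0$ as $j\to\infty$. So $m$ avoids boundaries.

\textbf{Factorization.} Sample $Z$ from $m$ together with its genealogy, and fix $A\in\AAA_d$. Let $H_{n,j,k}$ be the event that
\begin{itemize}
\item all the initial balls have generation at most $n$, and there are $j+k$ balls of generation $n$;
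\item of the Cantor sets descending from these $j+k$ balls, $j$ lie in $A$ and $k$ lie in $T\setminus A$.
\end{itemize}
The sets $Z\cap A$ and $Z\setminus A$ are a.s.\ compact, hence a positive distance apart. So a.s.\ one of the events $H_{n,j,k}$ occurs.

Condition on the number and the generations, all at most $n$, of the initial balls. The centers of the balls of generation $n$ then have a joint density, and given the centers these balls branch independently. So the joint law of their Cantor sets is absolutely continuous with respect to a power of $\Lambda_n$. Also $\Lambda_n^{*j}\ll m$ for all $j$. It follows, first on each $H_{n,j,k}$ and then overall, that the law of $(Z\cap A,Z\setminus A)$ is absolutely continuous with respect to
\[m(\cdot\cap\{Z\subset A\})\times m(\cdot\cap\{Z\subset T\setminus A\}).\]
This product is dominated by $m_A\times m_{T\setminus A}$, so $m\ll m_A*m_{T\setminus A}$. It is also dominated by $m\times m$, so $m_A\ll m$ and $m_{T\setminus A}\ll m$. Hence $m_A*m_{T\setminus A}\ll m*m\ll m$, and \ref{F2} holds.

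\textbf{Dimension.} Each of our Cantor sets is covered by at most $2^j$ balls of radius $r_j$. By \eqref{eq:radii} its dimension is at most $\theta$. For the lower bound give all its balls of generation $j$ the mass $2^{-j}$. These balls are disjoint, so a set whose diameter lies in $[r_{j+1},r_j)$ meets at most $c_d$ of them, with $c_d$ depending only on $d$. Its mass is therefore at most $c_d2^{-j}$, which is $O(r_{j+1}^{\theta'})$ for every $\theta'<\theta$. By the mass distribution principle the dimension is $\theta$. The same then holds for non-empty finite unions of such sets.

Theorem~\ref{thm:realization} applied to $m$ gives the required noise.
\end{proof}

\end{document}
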